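# The traveling salesman theorem at the critical exponent in the Heisenberg group and in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of the first Heisenberg group lies on a rectifiable curve if and only if it is bounded and the fourth powers of its ordinary β-numbers are summable. This makes the inequality of Li and Schul two-sided and answers their endpoint question. In every Carnot group we determine the best exponent in their inequality. It can be far smaller than twice the step, the best exponent previously known. Finally, we classify the Carnot groups in which Jones's theorem holds for ordinary β-numbers. They include all free Carnot groups and all Carnot groups of rank two.

## 1. Introduction

Let $G$ be a nonabelian Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$ and homogeneous dimension $Q$. Let $d$ be the Carnot–Carathéodory distance defined by a Euclidean norm on $V_1$. A *horizontal line* is a set $\{ge^{tX}:t\in\mathbb R\}$ with $g\in G$ and $X\in V_1$ a unit vector. For $E\subset G$ put
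$$
\beta_E(x,r)=\inf_L\sup_{z\in E\cap B(x,r)}\frac{d(z,L)}r,\qquad
S_p(E)=\int_0^\infty\!\!\int_G\beta_E(x,r)^p\,dx\,\frac{dr}{r^Q}.
$$
Here $L$ ranges over horizontal lines, balls are closed, an empty supremum is $0$, and $dx$ is Haar measure. Let $\mathcal L(E)$ be the infimum of the lengths of curves containing $E$. For a continuum $\Gamma$ one has $\mathcal H^1(\Gamma)\le\mathcal L(\Gamma)\le2\mathcal H^1(\Gamma)$.

### Previous results

In Euclidean space, $\mathcal L(E)\asymp\operatorname{diam}E+S_2(E)$, by Jones [Jo] and Okikiolu [O].

In the first Heisenberg group $\mathbb H$, Li and Schul [LS1] proved $S_4(E)\lesssim\mathcal L(E)$. A modification of Juillet's example [Ju] shows that $4$ cannot be lowered. The converse inequality $\mathcal L(E)\lesssim\operatorname{diam}E+S_p(E)$ was proved for $p=2$ by Ferrari, Franchi and Pajot [FFP], and for all $p<4$ by Li and Schul [LS2]. The case $p=4$ was asked in [LS1] and is recorded as open in [Li] and [FV]. A related endpoint result, for a singular integral on Ahlfors regular sets, is due to Chousionis, Li and Zhang; see the introduction of [Z].

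In a general Carnot group, Chousionis, Li and Zimmerman [CLZ] proved $S_{2s^2}(E)\lesssim\mathcal L(E)$. Li then characterized subsets of rectifiable curves using the larger *stratified* numbers
$$
\hat\beta_E(x,r)^{2s}=\inf_L\sum_{i=1}^s\sup_{z\in E\cap B(x,r)}\Big(\frac{d(\pi_iz,\pi_iL)}r\Big)^{2i},
$$
where $\pi_i$ is the quotient by the layers above $V_i$.

**Theorem** (Li [Li, Theorem 1.5]). *For every $E\subset G$,*
$$
\mathcal L(E)\asymp\operatorname{diam}E+\int_0^\infty\!\!\int_G\hat\beta_E(x,r)^{2s}\,dx\,\frac{dr}{r^Q}.
$$

In particular $S_{2s}(E)\lesssim\mathcal L(E)$. Li also showed that in $\mathbb R^2\times\mathbb H$ no exponent gives a two-sided theorem for the ordinary β-numbers.

### New results

**Theorem A.** *For every $E\subset\mathbb H$,*
$$
\mathcal L(E)\asymp\operatorname{diam}E+S_4(E).
$$

In general the relevant invariant is
$$
\kappa=\max\{j:\operatorname{ad}_X^{\,j-1}Y\ne0\text{ for some }X,Y\in V_1\},\qquad 2\le\kappa\le s.
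$$

**Theorem B.** *In every nonabelian Carnot group, $S_{2\kappa}(E)\lesssim\mathcal L(E)$ for all $E$. For each $0<p<2\kappa$ there is a rectifiable curve $\Gamma$ with $S_p(\Gamma)=\infty$.*

For an integer $2\le m\le\kappa$, consider the following condition on the Lie algebra.

> $(C_m)$ There is a positive, even, $1$-homogeneous $C^2$ function $F$ on $V_1\setminus\{0\}$ such that $D^2F(X)[Y,Y]<0$ for every orthonormal pair $X,Y\in V_1$ with $\operatorname{ad}_X^{\,m-1}Y=0$.

The condition holds trivially if there is no such pair.

**Theorem C.** *If $(C_m)$ holds, then for all $E\subset G$,*
$$
\mathcal L(E)\lesssim\operatorname{diam}E+S_{2m}(E).\tag{1}
$$
*Moreover, for $p>0$ the following are equivalent.*

1. *$\mathcal L(E)\asymp\operatorname{diam}E+S_p(E)$ for all $E\subset G$.*
2. *A set $E\subset G$ lies on a rectifiable curve if and only if $\operatorname{diam}E+S_p(E)<\infty$.*
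3. *$p=2\kappa$ and $(C_\kappa)$ holds.*

In $\mathbb H$ no orthonormal horizontal pair commutes. So Theorem A follows from [LS1] and (1) with $m=2$.

**Corollary D.** *The two-sided theorem holds:*

- *(a) in every free Carnot group of step $s$, with $p=2s$;*
- *(b) in every Carnot group with $\dim V_1=2$, with $p=2\kappa$ (for the Engel group, $p=6$);*
- *(c) in a group of step two if and only if no two linearly independent horizontal vectors commute, and then $p=4$;*
- *(d) with $p=8$ in some group of step $s$, for each $s\ge4$.*

Part (d) shows that the gain of Theorem B over the exponent $2s$ is unbounded.

### Method

Two horizontal lines that are $\eta$-close at $s+1$ separated points have projections that are $\eta^m$-close after applying $\operatorname{ad}_X^{m-1}$. We iterate this fact down the scales until $E$ no longer contains enough separated points. The scales where the iteration stops cost only a small multiple of $\mathcal L(E)$, which can be absorbed. This proves (1) in Sections 2–5, without using any earlier traveling salesman theorem. Section 6 proves the inequality in Theorem B, using Li's theorem and Young's integral estimate. Sections 7 and 8 prove the sharpness statements.

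Several devices are borrowed. Charging for free ends in Section 4 follows Jones's construction [Jo]. The summation over scales in Section 6 follows [O, LS1]. The combination of projected β-numbers with weak horizontal flatness appears in [FPZ]. The curves of Section 7 are lifts, as in [Ju], of curves built from a Kahane-type $4$-adic martingale. The function $F$ is extracted from them by Burkholder's Bellman function method.

## 2. Notation

We identify $G$ with its Lie algebra, write $\delta_t$ for the dilations, and put $\|g\|=d(0,g)\asymp\max_j|g_j|^{1/j}$. The projection $\pi:G\to V_1$ is a $1$-Lipschitz homomorphism and is isometric on horizontal lines. An $r$-separated subset of a ball of radius $R\ge r$ has $O((R/r)^Q)$ points. With $m$ fixed, write
$$T_X=\operatorname{ad}_X^{\,m-1}|_{V_1}.$$
Note that $T_XX=0$. Implicit constants may depend on $G$, $p$, the function $F$, and the constant $A\ge2$ below.

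Let $E$ be bounded with at least two points. Put $r_k=2^{-k}$, and define $k_0$ by $\operatorname{diam}E<r_{k_0}\le2\operatorname{diam}E$. For a function $f(x,k)\ge0$ of $x\in E$ and $k\ge k_0$, set
$$
\|f\|_E^2=\sum_{k\ge k_0}r_k\sup_N\sum_{x\in N}f(x,k)^2,
$$
where $N$ ranges over the $r_k$-separated subsets of $E$. This satisfies the triangle inequality. For $j\ge0$ let
$$f^{(j)}(x,k)=\sup\{f(z,k+j):z\in E\cap B(x,Ar_k)\}.$$
Then
$$
\|f^{(j)}\|_E\lesssim2^{j/2}\|f\|_E.\tag{2}
$$
To see this, split $N$ into boundedly many $(2A+1)r_k$-separated classes. Points $z$ chosen for the members of one class are $r_k$-separated, hence $r_{k+j}$-separated, and $r_k=2^jr_{k+j}$.

Let $b(x,k)=2A\,\beta_E(x,2Ar_k)\le 2A$. By compactness there is a horizontal line $L(x,k)$, with unit direction $X(x,k)$, such that $E\cap B(x,2Ar_k)$ lies within $b(x,k)r_k$ of $L(x,k)$. Let $b^\pi(x,k)$ be the least number such that $\pi(E\cap B(x,2Ar_k))$ lies within $b^\pi(x,k)r_k$ of an affine line of $V_1$.

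If $y\in B(x,r_k/3)$ and $3Ar_k<r\le6Ar_k$, then $b(x,k)\lesssim\beta_E(y,r)$. These regions of pairs $(y,r)$ have $dy\,dr/r^Q$-measure comparable to $r_k$. They are disjoint as $k$ varies and $x$ ranges over an $r_k$-separated set. Hence
$$
\|b^{p/2}\|_E^2\lesssim S_p(E).\tag{3}
$$
The same argument, applied to the terms $i=s$ and $i=1$ in Li's theorem, gives
$$
\|b^s\|_E^2+\|b^\pi\|_E^2\lesssim\mathcal L(E).\tag{4}
$$
We use (4) only in Section 6.

## 3. From horizontal flatness to flatness of the projection

Fix $\sigma=1/(32s)$.

**Lemma 1.** *Let $z_0,\dots,z_s\in B(z_0,r)$ be $\sigma r$-separated, and suppose each lies within $\eta r$ of both horizontal lines $L$ and $L'$. Let $o\in L$ and $o'\in L'$ be nearest points to $z_0$. Let $X,X'$ be unit directions of $L,L'$ with $\langle X,X'\rangle\ge0$. Then $d(e^X,e^{X'})\lesssim\eta$, and for every unit $W\in V_1$,*
$$
|T_W(\pi o'-\pi o)|\lesssim r\big(\eta+d(e^X,e^W)\big)^m.
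$$

*Proof.* By dilation take $r=1$. If $\eta\ge\sigma/100$ both claims are trivial, so assume $\eta<\sigma/100$.

Choose $t_i,t_i'$, with $t_0=t_0'=0$, so that $oe^{t_iX}$ and $o'e^{t_i'X'}$ are within $\eta$ of $z_i$. The $t_i$ lie in $[-2,2]$ and are $\sigma/2$-separated. Projecting gives $|t_iX-t_i'X'|\le4\eta$. For $i\ge1$ the numbers $t_i,t_i'$ have the same sign, since otherwise $|t_iX-t_i'X'|\ge|t_i|>4\eta$. Thus $|t_i-t_i'|\le4\eta$.

Put $g=o^{-1}o'$ and $P(t)=e^{-tX}ge^{tX'}$. We have shown that $\|P(t_i)\|\le6\eta$. By the Baker–Campbell–Hausdorff formula, the $V_j$-component $P_j(t)$ is a polynomial of degree at most $j\le s$. By Lagrange interpolation all its coefficients are $O(\eta^j)$. In particular $\|P(t)\|\lesssim\eta$ on $[0,1]$.

As $t\to\infty$,
$$\delta_{1/t}P(t)=e^{-X}(\delta_{1/t}g)e^{X'}\to e^{-X}e^{X'}.$$
So the $V_j$-component of $e^{-X}e^{X'}$ is the coefficient of $t^j$ in $P_j$. This gives $d(e^X,e^{X'})\lesssim\eta$.

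For $0\le t\le1$, write
$$e^{-tW}ge^{tW}=(e^{-tW}e^{tX})\,P(t)\,(e^{-tX'}e^{tW}).$$
By homogeneity this has norm $O(\eta+d(e^X,e^W))$. It equals $e^{-t\operatorname{ad}_W}g$, whose $V_m$-component is a polynomial with $t^{m-1}$-coefficient $\pm T_W\pi(g)/(m-1)!$. The second claim follows. ∎

Call $(z,k)$ *sparse* if no $\sigma r_k$-separated subset of $E\cap B(z,r_k)$ containing $z$ has $s+1$ points. Let $\chi(z,k)$ be the indicator of this property.

**Lemma 2.** $\|\chi\|_E^2\lesssim\mathcal L(E)$.

*Proof.* Let $\Gamma\supset E$ be a curve. The scales $r_k\ge\frac12\operatorname{diam}E$ contribute $O(\operatorname{diam}E)$.

At a smaller scale, let $(z,k)$ be sparse. Then $E\cap B(z,r_k)$ is covered by at most $s$ balls $B(z_i,\sigma r_k)$. Put
$$
\Gamma_{z,k}=\Gamma\cap B(z,r_k/4)\setminus\bigcup_iB(z_i,2\sigma r_k).
$$
The $1$-Lipschitz function $d(z,\cdot)$ takes every value in $[0,r_k/4]$ on $\Gamma$. It maps the removed balls to a set of measure at most $4s\sigma r_k=r_k/8$. Hence $\mathcal H^1(\Gamma_{z,k})\ge r_k/8$.

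For fixed $k$ and $r_k$-separated points $z$, the sets $\Gamma_{z,k}$ are disjoint. Every $w\in\Gamma_{z,k}$ satisfies $\sigma r_k\le d(w,E)\le r_k/4$, so $w$ occurs for boundedly many $k$. Summing proves the lemma. ∎

Define
$$
a(x,k)=r_k^{-1}\sup\{|T_{X(x,k)}(\pi z-\pi z')|:z,z'\in E\cap B(x,Ar_k)\}.
$$

**Proposition 3.** *For all $0<\zeta\le1$, with a constant independent of $\zeta$,*
$$
\|a\|_E^2\lesssim\zeta^{2-2m}S_{2m}(E)+\zeta^2\mathcal L(E).
$$

*Proof.* Fix $x,k$ and $z\in E\cap B(x,Ar_k)$. Put $L_{-1}=L(x,k)$ and $b_{-1}=b(x,k)$. For $i\ge0$ put $L_i=L(z,k+i)$ and $b_i=b(z,k+i)$. Let $o_i\in L_i$ be a nearest point to $z$. Starting from $X_{-1}=W=X(x,k)$, orient the directions $X_i$ so that $\langle X_{i-1},X_i\rangle\ge0$. Let $n\le\infty$ be the first $i\ge0$ for which $(z,k+i)$ is sparse.

For $0\le i<n$, Lemma 1 applies to $L_{i-1},L_i$ with $z_0=z$, $r=r_{k+i}$ and $\eta=2b_{i-1}+b_i$. Its first conclusion, summed over earlier indices, gives $d(e^{X_{i-1}},e^W)\lesssim b_{-1}+\dots+b_{i-1}$. Its second conclusion then gives
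$$
|T_W(\pi o_i-\pi o_{i-1})|\lesssim r_{k+i}(b_{-1}+\dots+b_i)^m\le r_{k+i}(i+2)^{m-1}\sum_{j=-1}^ib_j^m.
$$
If $n=\infty$, then $o_i\to z$. Otherwise
$$
|T_W(\pi z-\pi o_{n-1})|\lesssim r_{k+n}b_{n-1}\le r_{k+n}\big(\zeta\chi(z,k+n)+\zeta^{1-m}b_{n-1}^m\big).
$$
Add these estimates. Since $T_W\circ\pi$ is constant on $L_{-1}$, we obtain the pointwise bound
$$
a\lesssim\zeta^{1-m}\Big(b^m+\sum_{j\ge0}2^{-3j/4}(b^m)^{(j)}\Big)+\zeta\sum_{j\ge0}2^{-j}\chi^{(j)}.
$$
By (2), $\|a\|_E\lesssim\zeta^{1-m}\|b^m\|_E+\zeta\|\chi\|_E$. Now apply (3) and Lemma 2. ∎

## 4. Graphs on nets

In this section $E$ is finite. Let $F$ be an even, $1$-homogeneous function on $V_1$ with $|v|\le F(v)\le\Lambda|v|$. It need not be convex. Fix
$$
\lambda=4\Lambda+2,\qquad R=2\lambda+4,\qquad A=10R,\qquad0<\varepsilon\le1/32.
$$
Choose maximal $r_k$-separated sets $N_{k_0}\subset N_{k_0+1}\subset\cdots$ in $E$. Every point of $E$ is at distance less than $r_k$ from $N_k$.

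Say that $z$ is *between* $y$ and $y'$ if $\max\{d(y,z),d(z,y')\}<d(y,y')$. Let $\mathcal G_k$ be the graph on $N_k$ that joins distinct $y,y'$ when $d(y,y')\le Rr_k$ and no point of $N_k$ is between them. By induction on the distance, any two points of $N_k$ at distance at most $Rr_k$ are connected in $\mathcal G_k$. Degrees are bounded, and $\mathcal G_k$ has no edges for large $k$.

**Local order.** Write $r=r_k$. Call $x\in N_k$ *flat* if $b(x,k)\le\varepsilon$. For such $x$, put $t(y)=\langle\pi y,X(x,k)\rangle$. For $y,y'\in N_{k+1}\cap B(x,Ar)$,
$$
|t(y)-t(y')|\le|\pi y-\pi y'|\le d(y,y')\le|t(y)-t(y')|+4\varepsilon r.\tag{5}
$$
These points are $r/2$-separated and $8\varepsilon<1/2$. So $t$ orders them linearly, and betweenness in this order is the metric betweenness defined above. In particular, the orders given by different flat vertices agree on overlaps, up to reversal.

Let $j\in\{k,k+1\}$ and $y\in N_j\cap B(x,(A-R)r)$. The neighbours of $y$ in $\mathcal G_j$ are exactly its predecessor and successor in $N_j$, whenever these exist within distance $Rr_j$. Thus $y$ has two *sides* at level $j$. Each side either carries one edge or is *free*.

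**Chains.** An edge $e=xx'$ of $\mathcal G_k$ is *clean* if both endpoints are flat. Its *chain* $x=y_0,\dots,y_n=x'$ lists in order the points of $N_{k+1}$ from $x$ to $x'$. Put
$$
v_i=\pi y_i-\pi y_{i-1},\qquad\operatorname{ex}(e)=\Big(\sum_iF(v_i)-F\big(\sum_iv_i\big)\Big)_+.
$$
With $X=\pm X(x,k)$ suitably oriented,
$$
v_i=\tau_i(X+Y_i),\quad Y_i\perp X,\quad|Y_i|\le8\varepsilon,\quad\tau_i\ge r/4,\quad\sum_i\tau_i\le Rr.\tag{6}
$$
A clean edge is *regular* if all the pairs $y_{i-1}y_i$ are edges of $\mathcal G_{k+1}$. These are then its *children*. Every other edge, clean or not, is *terminal*.

Let $\nu_k$ be the number of nonflat vertices of $\mathcal G_k$. Let $n_k$ be the number of terminal edges plus the number of vertices that are nonflat or have degree different from $2$.

**Lemma 4.**
$$
\mathcal L(E)\lesssim\sum_{k\ge k_0}r_kn_k\lesssim\operatorname{diam}E+\sum_{k\ge k_0}\Big(r_k\nu_k+\sum_{e\in\mathcal G_k\text{ clean}}\operatorname{ex}(e)\Big).
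$$

*Proof.* By induction, $\mathcal G_k$ together with the terminal edges of earlier levels is connected. Indeed, the endpoints of a regular edge are connected in $\mathcal G_{k+1}$, and each point of $N_{k+1}$ is connected in $\mathcal G_{k+1}$ to a point of $N_k$. For large $k$ this says that the terminal edges connect $E$. Realizing them by geodesics and traversing each twice proves the first inequality.

For the second, define $W_j=\sum_{y\in N_j}w_j(y)$, where
$$
w_j(y)=\tfrac12\sum_{yy'\in\mathcal G_j}F(\pi y-\pi y')+\lambda r_j(2-\deg_jy).
$$
Always $|w_j(y)|\lesssim r_j$. Where the local order is defined, $w_j(y)$ is the sum of the weights of the two sides of $y$. A side carrying an edge $yy'$ weighs $\frac12F(\pi y-\pi y')$, and a free side weighs $\lambda r_j$.

Fix $k$. We group sides of levels $k$ and $k+1$ into blocks. For each block, let $\Delta$ be its weight at level $k+1$ minus its weight at level $k$.

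*The block of a clean edge $e$.* It consists of the two level-$k$ sides carrying $e$, and the facing level-$(k+1)$ sides of each consecutive pair in the chain. A pair that is an edge contributes $F(v_i)$. Any other pair contributes $\lambda r$, and by (5) it satisfies
$$F(v_i)\ge Rr/2-4\varepsilon r\ge\lambda r+r.$$
Hence $\Delta\le\operatorname{ex}(e)$ if $e$ is regular, and $\Delta\le\operatorname{ex}(e)-r$ if $e$ is terminal.

*The block of a free side of a flat $x\in N_k$.* Let $y_0=x$, and let $y_1,\dots,y_n$, with $n\ge0$, be the points of $N_{k+1}$ on that side at distance less than $r$ from $x$, in order. The block consists of the given side, the facing level-$(k+1)$ sides of each pair $y_{i-1}y_i$, and the outer level-$(k+1)$ side of $y_n$. All these pairs are edges, and by (5) their total weight is at most $2\Lambda r$.

The outer side of $y_n$ is free. Otherwise $y_n$ has a further neighbour $y'$, with $r\le d(x,y')\le(R/2+1)r$. A point of $N_k$ at distance less than $r$ from $y'$ then lies on the given side of $x$ and within $Rr$ of $x$. This contradicts the freeness of that side. Therefore
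$$\Delta\le2\Lambda r+\lambda r/2-\lambda r=-r.$$

*The blocks are disjoint and cover the flat region.* At level $k$ this is clear. Consider the right side of a point $y\in N_{k+1}$ within $Rr$ of a flat vertex. Let $x^-$ be the last point of $N_k$ with $x^-\le y$, and let $x^+$ be the first with $x^+>y$, when they exist. At least one of them is at distance less than $r$ from $y$.

If $x^-x^+$ is an edge, only its block can contain the side. Otherwise exactly one of $x^\pm$ is at distance less than $r$ from $y$. Then the right side of $x^-$, respectively the left side of $x^+$, is free, and only its block can contain the side. In either case the block exists and contains the side if every point of $N_k\cap B(y,2Rr)$ is flat. Left sides are symmetric. In particular, distinct edges have distinct children.

Only $O(\nu_k)$ points of $N_{k+1}$ are within $2Rr$ of a nonflat vertex, and only $O(\nu_k)$ edges are not clean. Consequently
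$$
W_{k+1}-W_k\le-r_kn_k+Cr_k\nu_k+\sum_{e\in\mathcal G_k\text{ clean}}\operatorname{ex}(e).
$$
Sum over $k$, using $W_{k_0}=2\lambda r_{k_0}$ and $W_k\ge0$ for large $k$. ∎

## 5. Proof of (1) and Theorem A

Let $F$ be as in $(C_m)$, scaled so that $F(v)\ge|v|$. The sets of orthonormal pairs on which $D^2F(X)[Y,Y]<2K|T_XY|^2$ are open and increase with $K$. By $(C_m)$ they cover the compact set of all orthonormal pairs, so one value of $K$ works for all pairs. By uniform continuity we can fix $\varepsilon\le1/32$ so that, for every unit $X$, the function
$$
Y\mapsto F(X+Y)-K|T_XY|^2
$$
is concave on $\{Y\perp X:|Y|\le8\varepsilon\}$.

Let $E$ be finite and let $e=xx'$ be a clean edge of $\mathcal G_k$. Jensen's inequality, with weights proportional to the $\tau_i$ in (6), gives
$$
\operatorname{ex}(e)\le K\sum_i\tau_i|T_XY_i|^2=K\sum_i\frac{|T_Xv_i|^2}{\tau_i}\lesssim a(x,k)^2r_k.
$$
Also $\sum_kr_k\nu_k\le\varepsilon^{-2m}\|b^m\|_E^2$. Lemma 4, Proposition 3 and (3) now give
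$$
\mathcal L(E)\le C\operatorname{diam}E+C\zeta^{2-2m}S_{2m}(E)+C\zeta^2\mathcal L(E),
$$
with $C$ independent of $\zeta$ and $E$. Since $E$ is finite, $\mathcal L(E)<\infty$. Choosing $C\zeta^2\le1/2$ proves (1) for finite sets.

For general $E$ with finite right-hand side, take increasing finite subsets with dense union. The right-hand side of (1) is monotone in the set. By the Arzelà–Ascoli theorem, the resulting curves have a subsequential limit that contains $E$ and satisfies the same length bound. This proves (1), and hence Theorem A. ∎

## 6. The inequality in Theorem B

Define $q\in(1,2)$ by $1/q=1/2+1/(4Q)$. For a function on an interval, let
$$
\operatorname{Var}f=\sup_{t_0<\dots<t_n}\Big(\sum_i|f(t_i)-f(t_{i-1})|^q\Big)^{1/q}.
$$
This seminorm is at most the total variation. Suppose the functions $f_\iota$ are supported on intervals with disjoint interiors and vanish at their endpoints. Each increment of $\sum f_\iota$ involves at most two of them, so
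$$
\operatorname{Var}\Big(\sum f_\iota\Big)\le2\Big(\sum(\operatorname{Var}f_\iota)^q\Big)^{1/q}.\tag{7}
$$
We also use Young's estimate [Y], valid because $q<2$: for real Lipschitz functions $f,g$,
$$
\operatorname{Var}\Big(t\mapsto\int_{t_0}^tf\,dg\Big)\lesssim(\sup|f|+\operatorname{Var}f)\operatorname{Var}g.\tag{8}
$$
The norm $\sup|f|+\operatorname{Var}f$ is submultiplicative, and is at most $2\operatorname{Var}f$ if $f$ vanishes somewhere.

**Lemma 5.** *Let $\gamma:[t_0,t_1]\to G$ be Lipschitz and let $X\in V_1$ be a unit vector. Write $\pi\gamma(t)-\pi\gamma(t_0)=\tau(t)X+y(t)$ with $y\perp X$. Then for all $t$,*
$$
d\big(\gamma(t),\gamma(t_0)e^{\tau(t)X}\big)\lesssim\mu:=\max_{1\le j\le\kappa}\Big((\operatorname{Var}\tau)^{j-1}\operatorname{Var}(\operatorname{ad}_X^{\,j-1}y)\Big)^{1/j}.
$$

*Proof.* Fix $t_*$, put $\tau_*=\tau(t_*)$, and let
$$
g(t)=e^{-\tau_*X}\gamma(t_0)^{-1}\gamma(t)e^{(\tau_*-\tau(t))X}.
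$$
Then $g(t_0)=0$, and we must bound $\|g(t_*)\|$. The left logarithmic derivative of $g$ is $e^{(\tau-\tau_*)\operatorname{ad}_X}y'$. This equals $z'$, where $z$ has $V_j$-component
$$
z_j(t)=\int_{t_0}^t\frac{(\tau-\tau_*)^{j-1}}{(j-1)!}\,d(\operatorname{ad}_X^{\,j-1}y).
$$
By the definition of $\kappa$, $z_j=0$ for $j>\kappa$. By (8), $\operatorname{Var}z_j\lesssim\mu^j$ for all $j$.

In exponential coordinates, $g'=z'+\frac12[g,z']+\frac1{12}[g,[g,z']]+\cdots$, a finite sum. Thus each coordinate of $g_j'$ is a sum of terms of the following form: a coordinate of some $z_i'$, times a monomial of weighted degree $j-i$ in the coordinates of $g_1,\dots,g_{j-1}$. Induction on $j$ and (8) give $\operatorname{Var}g_j\lesssim\mu^j$. Hence $\|g(t_*)\|\lesssim\mu$. ∎

We now prove $S_{2\kappa}(E)\lesssim\mathcal L(E)$.

**Reduction to a discrete sum.** We may assume $E$ is finite. Indeed, if finite sets $E_n$ increase to a dense subset of $E$, a limit of optimal lines shows that $\beta_E(x,r)\le2\lim_n\beta_{E_n}(x,2r)$, and monotone convergence applies.

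Use Section 4 with $F=|\cdot|$ and $\varepsilon=1/32$. A ball of radius $r\in(r_{k+1},r_k]$ that meets $E$ lies in $B(x,4r_k)$ for some $x\in N_k$. For $r>r_{k_0}$ we have $\beta_E\le\operatorname{diam}E/r$. Therefore
$$
S_{2\kappa}(E)\lesssim\operatorname{diam}E+\sum_{k\ge k_0}r_k\sum_{x\in N_k}\beta_E(x,4r_k)^{2\kappa}.\tag{9}
$$

**Weights on edges.** Consider a clean edge $e=xx'$ of level $k$, and let $\bar Y=\sum\tau_iY_i/\sum\tau_i$ in (6). The vectors $v_i$ have length at least $r_k/4$ and lie within $2b^\pi(x,k)r_k$ of a single line through the origin. So the lines $\mathbb Rv_i$ make mutual angles $O(b^\pi(x,k))$, and
$$
|Y_i-\bar Y|\lesssim b^\pi(x,k).\tag{10}
$$
Taylor expansion of $Y\mapsto|X+Y|$ at $\bar Y$ gives $\operatorname{ex}(e)\lesssim b^\pi(x,k)^2r_k$.

Set $\alpha(e)=b^\pi(x,k)$ for a regular edge, choosing either endpoint, and $\alpha(e)=1$ for a terminal edge. Since $\sum r_k\nu_k\lesssim\|b^s\|_E^2$, Lemma 4 and (4) give
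$$
\sum_kr_kn_k+\sum_kr_k\sum_{e\in\mathcal G_k}\alpha(e)^2\lesssim\mathcal L(E).\tag{11}
$$

Call $x\in N_k$ *good* if every point of $N_k\cap B(x,6r_k)$ is flat and has degree $2$. By (11), the other points contribute $O(\mathcal L(E))$ to (9).

**A curve near a good point.** Fix a good $x\in N_k$. The edges incident to $N_k\cap B(x,6r_k)$ form a path $\mathcal E_k$ with boundedly many edges. For $i\ge k$, let $\mathcal E_{i+1}$ consist of the children of the regular edges of $\mathcal E_i$. All these edges lie in $B(x,Cr_k)$, and $\mathcal E_i$ is empty for large $i$. Put
$$
\Omega(x,k)=\sum_{n\ge0}2^{-n}\Big(\sum_{e\in\mathcal E_{k+n}}\alpha(e)^q\Big)^{1/q}.
$$
We claim that
$$
\beta_E(x,4r_k)^\kappa\lesssim b^\pi(x,k)+\Omega(x,k).\tag{12}
$$
We may assume $\Omega=\Omega(x,k)\le1$.

Starting with the path $\mathcal E_k$, repeatedly replace each regular edge by its children and each terminal edge by a geodesic. This produces a Lipschitz curve $\gamma$. Give each edge a parameter interval, dividing the interval of a regular edge among its children in proportion to the $\tau_i$. Then
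$$\pi\gamma=c_0+\sum_{i\ge k}\sum_{e\in\mathcal E_i}f_e,$$
where $c_0$ is the projected polygon of $\mathcal E_k$, and $f_e$ is the change made when $e$ is replaced. The function $f_e$ is supported on the interval of $e$ and vanishes at its endpoints. For $e\in\mathcal E_i$, its total variation is $O(\alpha(e)r_i)$. This is clear for terminal edges. For regular edges it follows from (10), because the increments of $f_e$ are the vectors $\tau_l(Y_l-\bar Y)$.

By (7), $\operatorname{Var}(\pi\gamma-c_0)\lesssim\Omega r_k$. Apply Lemma 5 with the direction of an optimal line for $b^\pi(x,k)$. Then $\operatorname{Var}\tau\lesssim r_k$ and $\operatorname{Var}y\lesssim(b^\pi+\Omega)r_k$. So $\gamma$ lies within $C(b^\pi+\Omega)^{1/\kappa}r_k$ of a horizontal line.

It remains to show that each $z\in E\cap B(x,4r_k)$ is close to $\gamma$. Consider the statement:

$(*_i)$ Every point of $N_i\cap B(z,2r_i)$ is incident to two edges of $\mathcal E_i$.

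It holds for $i=k$ and fails for large $i$. Suppose $(*_i)$ holds and all the edges in question are regular. A point $y\in N_{i+1}\cap B(z,2r_{i+1})$ is at distance less than $r_i$ from some $y'\in N_i\cap B(z,2r_i)$. The two edges at $y'$ have length at least $r_i$. So $y$ is either $y'$ or an interior point of one of their chains, and $(*_{i+1})$ follows.

Hence, for some $i$, a terminal edge of $\mathcal E_i$ has an endpoint in $B(z,2r_i)$. That endpoint lies on $\gamma$, and the edge forces $\Omega\ge r_i/r_k$. Thus $d(z,\gamma)\le2\Omega r_k$, which proves (12).

**Summation.** Since $\#\mathcal E_{k+n}\lesssim2^{Qn}$, Hölder's inequality and the choice of $q$ give
$$
r_k^{1/2}\Omega(x,k)\lesssim\sum_{n\ge0}2^{-n/4}\Big(r_{k+n}\sum_{e\in\mathcal E_{k+n}}\alpha(e)^2\Big)^{1/2}.
$$
For fixed $k$ and $n$, a given edge of $\mathcal G_{k+n}$ occurs for boundedly many $x\in N_k$. Minkowski's inequality and (11) therefore yield
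$$\sum_kr_k\sum_{x\in N_k\text{ good}}\Omega(x,k)^2\lesssim\mathcal L(E).$$
Together with (4), (9) and (12), this proves $S_{2\kappa}(E)\lesssim\mathcal L(E)$. ∎

## 7. Model curves and sharpness

From now on $m=\kappa$. The parameter $\theta>0$ is sufficiently small, and implicit constants do not depend on it.

A *$\theta$-tree with root $M\in V_1\setminus\{0\}$* assigns vectors $M_J,D_J\in V_1$ to the $4$-adic intervals $J\subset[0,1]$, subject to these rules:

- $M_{[0,1]}=M$;
- $|D_J|<\theta|M_J|$, and only finitely many $D_J$ are nonzero;
- the four children of $J$, from left to right, have slopes $M_J,\ M_J+D_J,\ M_J-D_J,\ M_J$.

Let $\varphi_J$ be the tent function of height $|J|/4$ supported on the middle half of $J$. Put $c(t)=tM+\sum_JD_J\varphi_J(t)$. Let $\gamma$ be a horizontal lift of $c$, with image $\Gamma$ and length $\ell=\int_0^1|c'|$. Write
$$
X_J=\frac{M_J}{|M_J|},\qquad\rho_J=|M_J||J|,\qquad u_J=\frac{|D_J|}{|M_J|},\qquad w_J=\frac{|T_{X_J}D_J|}{|M_J|}.
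$$

**Lemma 6.** *We have $\mathcal L(\Gamma)=\ell$, $\operatorname{diam}\Gamma\lesssim|M|$, and $\beta_\Gamma\lesssim\theta^{1/\kappa}$ on every ball. Moreover,*
$$
S_{2\kappa}(\Gamma)\lesssim|M|+\sum_J(w_J^2+\theta^{2/\kappa}u_J^2)\rho_J.
$$

*Proof.* Let $J^+$ be the union of $J$ and its adjacent intervals of the same generation. Let $J'$ be such a neighbour and $P$ the last common ancestor of $J$ and $J'$. Since first and last children keep their parent's slope, $M_J$ and $M_{J'}$ are the slopes of adjacent children of $P$. In particular
$$M_{J'}-M_J\in\{\pm D_P,\pm2D_P\},\qquad|M_J|\asymp|M_P|,\qquad|X_J-X_P|\lesssim\theta.$$
Let $\mathcal P(J)$ be the set of these at most two ancestors $P$. Let $\mathcal D_i(J)$ be the set of $4$-adic intervals $I\subset J^+$ with $|I|=4^{-i}|J|$. For $I\in\mathcal D_i(J)$,
$$
|M_I|\le2(1+\theta)^i|M_J|,\qquad|X_I-X_J|\lesssim(i+1)\theta.\tag{13}
$$

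For a nonnegative family $f=(f_I)$, define
$$
(Hf)_J=\sum_{P\in\mathcal P(J)}f_P+\sum_{i\ge0}2^{-i/2}\Big(\rho_J^{-1}\sum_{I\in\mathcal D_i(J)}f_I^2\rho_I\Big)^{1/2}.
$$
Then
$$
\sup Hf\lesssim\sup f,\qquad\sum_J(Hf)_J^2\rho_J\lesssim\sum_Jf_J^2\rho_J.\tag{14}
$$
The first bound follows from (13). For the second, apply Minkowski's inequality to the sum over $i$. For the ancestor terms, note that a given $P$ belongs to $\mathcal P(J)$ for at most six $J$ in each later generation, and these have $\sum\rho_J\lesssim\rho_P$.

On $J^+$, the function $c(t)-tM_J$ is the sum of $\sum_{I\subset J^+}D_I\varphi_I$ and a function that is constant on $J$ and has slope $M_{J'}-M_J$ on each neighbour $J'$. By (13),
$$|T_{X_J}D_I|\lesssim|M_I|\big(w_I+(i+1)\theta u_I\big)\qquad(I\in\mathcal D_i(J)),$$
and the same holds for $I\in\mathcal P(J)$ with $i=0$. Apply (7) and Hölder's inequality in each generation. Since $Q\ge4$,
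$$(i+1)4^{i/(4Q)}\big((1+\theta)/4\big)^{i/2}\lesssim2^{-i/2},$$
and we obtain
$$
\operatorname{Var}_{J^+}(c-tM_J)\lesssim\rho_J(Hu)_J\lesssim\theta\rho_J,\qquad
\operatorname{Var}_{J^+}(T_{X_J}c)\lesssim\rho_J(Hw+\theta Hu)_J.\tag{15}
$$

Apply Lemma 5 with $X=X_J$. For $j<\kappa$ we have $(Hu)_J^{\kappa/j}\lesssim\theta^{1/\kappa}(Hu)_J$. So $\gamma(J^+)$ has diameter $O(\rho_J)$ and lies within $C\beta_J\rho_J$ of a horizontal line, where
$$
\beta_J^\kappa:=(Hw)_J+\theta^{1/\kappa}(Hu)_J\lesssim\theta.
$$

Next, suppose $t\in J$ and $|J|/4<|t-t'|\le|J|$. By (15), $|c(t)-c(t')|\ge\rho_J/8$. Hence $\gamma$ is injective and $\mathcal L(\Gamma)=\ell$. Passing to a child multiplies $\rho_J$ by a factor between $1/5$ and $1/3$. Applying the last inequality to the ancestors of $J$ therefore shows that
$$
\Gamma\cap B(\gamma(t),\rho_J/10)\subset\gamma(J^+)\qquad(t\in J).
$$

Suppose $\gamma(t)\in B(x,r)$ and $r\le|M|/20$. Choose $J\ni t$ with $\rho_J/100<r\le\rho_J/20$. Then $\beta_\Gamma(x,r)\lesssim\beta_J$. The pairs $(x,r)$ associated with a given $J$ have $dx\,dr/r^Q$-measure $O(\rho_J)$.

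For $r>|M|/20$, the case $J=[0,1]$ gives $\beta_\Gamma(x,r)\lesssim\theta^{1/\kappa}|M|/r$. Thus $S_{2\kappa}(\Gamma)\lesssim|M|+\sum_J\beta_J^{2\kappa}\rho_J$, and (14) finishes the proof. ∎

**End of the proof of Theorem B.** By the definition of $\kappa$ there is an orthonormal pair $X_*,Y$ with $T_{X_*}Y\ne0$. Fix $h\in(0,1/4)$ so that $|T_XY|\gtrsim1$ for unit $X$ within $5h$ of $\pm X_*$.

Take root $X_*$. In the first $n$ generations, put $D_J=\theta Y/2$ as long as $|M_J-X_*|<h$. Put $D_J=0$ otherwise. The slopes perform a lazy random walk, stopped at distance $h$ from $X_*$. For large $n$ it has stopped on at least half of $[0,1]$. By orthogonality of the $\varphi_J'$,
$$
\sum_J|D_J|^2|J|=2\int_0^1|c'-X_*|^2\ge h^2.
$$
For small $\theta$ we have $|X_J-X_*|\le2h$, and $\gamma$ is $2$-Lipschitz.

We apply Proposition 3 to $\Gamma$ with $A=2$. For $J=[t_-,t_+]$, let $x=\gamma(t_-)$ and $r_k=|J|$. In each generation these points $x$ are $r_k$-separated, because $\langle c(t),X_*\rangle=t$. Since $c(t_+)-c(t_-)=M_J|J|$ and $b(x,k)\lesssim\theta^{1/\kappa}$, the direction $X(x,k)$ is within $5h$ of $\pm X_*$. Finally,
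$$
c\Big(\frac{t_-+t_+}2\Big)-\frac{c(t_-)+c(t_+)}2=\frac{|J|}4D_J,
$$
so $a(x,k)\gtrsim|D_J|$. Hence $\|a\|_\Gamma^2\gtrsim1$.

Since $\mathcal L(\Gamma)\le2$, Proposition 3 with a fixed small $\zeta$ gives $S_{2\kappa}(\Gamma)\gtrsim1$. As $\beta_\Gamma\lesssim\theta^{1/\kappa}$, for $p<2\kappa$ we get
$$
S_p(\Gamma)\gtrsim\theta^{-(2\kappa-p)/\kappa}\to\infty\qquad(\theta\to0).
$$
By dilation there are curves of length at most $2^{-i}$ with $S_p\ge i$. Concatenating translates of them gives a rectifiable curve with $S_p=\infty$. ∎

## 8. The classification

**End of the proof of Theorem C.** Statement 3 implies statement 1 by (1) and Theorem B. Statement 1 clearly implies statement 2. Assume statement 2. By Theorem B, $p\ge2\kappa$.

*Step 1: a uniform inequality.* We claim that
$$
\mathcal L(E)\lesssim\operatorname{diam}E+S_p(E)\qquad\text{for all }E.\tag{16}
$$
If not, dilation gives sets $E_i$, $i\ge1$, with $\operatorname{diam}E_i+S_p(E_i)=100^{-i}$ and $\mathcal L(E_i)\ge i$. Translate $E_i$ to contain $e^{2^{-i}X}$, for a fixed unit $X$, and let $E=\bigcup E_i$.

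A ball $B(x,r)$ that meets two of these sets has $\|x\|\lesssim r$ and $\beta_E(x,r)\lesssim\min(1,1/r)$. Such balls contribute a finite amount to $S_p(E)$. The others contribute at most $\sum S_p(E_i)$. So $E$ is bounded, $S_p(E)<\infty$ and $\mathcal L(E)=\infty$, a contradiction.

*Step 2: $p=2\kappa$.* Take a tree with $|M|=1$ in which $D_J\perp M_J$ and $|D_J|=\theta|M_J|/2$ for $n$ generations. Then
$$\ell=\Big(\frac{1+\sqrt{1+\theta^2/4}}2\Big)^n\to\infty.$$
By (16), Lemma 6 and Theorem B,
$$
\ell\lesssim1+\theta^{(p-2\kappa)/\kappa}S_{2\kappa}(\Gamma)\lesssim1+\theta^{(p-2\kappa)/\kappa}\ell.
$$
If $p>2\kappa$, this fails for small $\theta$ and large $n$. So $p=2\kappa$.

*Step 3: construction of $F$.* Put
$$\psi(M,D)=\frac{|T_{M/|M|}D|^2+\theta^{2/\kappa}|D|^2}{|M|}.$$
By (16) and Lemma 6, there is $C_1$, independent of small $\theta$, such that every $\theta$-tree satisfies
$$
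\ell-C_1\sum_J|J|\,\psi(M_J,D_J)\le C_1|M|.
$$
Fix $\theta$ so small that $8C_1\theta^{2/\kappa}<1/2$. Let $U(M)$ be the supremum of the left side over $\theta$-trees with root $M$. Then $U$ is even and $1$-homogeneous, and $|M|\le U(M)\le C_1|M|$. It is lower semicontinuous, because for fixed $(D_J)$ the constraints are open in $M$ and the left side is continuous.

If $|D|<\theta|M|$, any four trees with roots $M,M+D,M-D,M$ combine to form a tree with root $M$. Hence
$$U(M)\ge\tfrac14\big(2U(M)+U(M+D)+U(M-D)\big)-C_1\psi(M,D),$$
that is,
$$
U(M+D)+U(M-D)-2U(M)\le4C_1\psi(M,D).\tag{17}
$$

Let $\phi$ be a smooth probability density on $SO(V_1)$, supported near the identity, and put $U_*(M)=\int U(OM)\phi(O)\,dO$. This function is even and $1$-homogeneous, and $U_*(M)\ge|M|$. It is smooth away from $0$, since $O'\mapsto U_*(O'M)$ is a convolution with $\phi$ and $SO(V_1)$ acts transitively on the sphere.

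Choose the support of $\phi$ so small that $|T_{OX}OY|^2\le\theta^{2/\kappa}$ for all $O$ in it and all orthonormal pairs $X,Y$ with $T_XY=0$. For such a pair, apply (17) with $M=OX$ and $D=tOY$. Integrate in $O$, divide by $t^2$, and let $t\to0$. This gives
$$
D^2U_*(X)[Y,Y]\le8C_1\theta^{2/\kappa}<\tfrac12.
$$
The corresponding second derivative of $|\cdot|$ equals $1$. So $F=U_*-\frac12|\cdot|$ satisfies $(C_\kappa)$. ∎

**Proof of Corollary D.**

(a) Two independent horizontal vectors $X,Y$ belong to a free generating set, so $\operatorname{ad}_X^{s-1}Y\ne0$. Thus $\kappa=s$ and $(C_s)$ holds trivially.

(b) Let $e_1,e_2$ be an orthonormal basis of $V_1$. For orthonormal $X,Y$ we have $T_XY=\pm\operatorname{ad}_X^{\kappa-2}[e_1,e_2]$. The last expression is a nonzero homogeneous polynomial in $X$, so it vanishes in only finitely many directions.

In polar coordinates, $F=rf(\omega)$ satisfies $D^2F(X)[Y,Y]=f(\omega)+f''(\omega)$ at the unit vector $X$ of angle $\omega$. There is a positive smooth $\pi$-periodic $f$ with $f+f''<0$ at any finitely many prescribed angles. So $(C_\kappa)$ holds.

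(c) Here $\kappa=2$. If no independent horizontal pair commutes, $(C_2)$ holds trivially. Otherwise $V_1$ contains an abelian plane. On that plane, $(C_2)$ would give a positive periodic $f$ with $f+f''<0$ everywhere. Integrating over a period shows that this is impossible.

(d) We use a classical pencil of nilpotent $3\times3$ matrices, spanned by $Z_1=E_{12}+E_{23}$ and $Z_2=E_{21}-E_{32}$. Every $Z$ in the span satisfies $Z^3=0$. Take the Lie subalgebra of $\mathfrak{sl}_3\otimes\mathbb R[t]/(t^{s+1})$ generated by $tZ_1,tZ_2$, stratified by the power of $t$.

With $H=[Z_1,Z_2]=\operatorname{diag}(1,-2,1)$, we have $\operatorname{ad}_H^2Z_1=9Z_1$. So $Z_1,Z_2$ have nonzero brackets of every length, and the step is $s$.

For $Z,W$ in the pencil, differentiating $Z^3=0$ gives $Z^2W+ZWZ+WZ^2=0$. Multiplying on the left by $Z^2$ gives $Z^2WZ^2=0$, and hence $\operatorname{ad}_Z^4W=6Z^2WZ^2=0$. On the other hand, $\operatorname{ad}_{Z_1}^3Z_2=6E_{13}\ne0$. Thus $\kappa=4$ for every $s\ge4$, and (b) applies with $p=8$. ∎
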